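\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cN{\mathcal{N}}
\def\eps{\epsilon}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}

\title{Intrinsic Diophantine Approximation on the Cantor set with reduced denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the metric form of Mahler's problem on approximating points of the middle third Cantor set by rationals in that set. The size of a rational is measured by its denominator in lowest terms. For every non-increasing approximating function we prove analogues of the theorems of Khintchine and Jarn\'ik, governed by an explicit series. We also prove an asymptotic formula for the number of rationals of bounded denominator in the Cantor set. The formula shows that almost all of these rationals come from large divisors of the numbers $3^n\pm1$.
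\end{abstract}

\section{Introduction}

In 1984 Mahler \cite{Mah} asked how well the points of the middle third Cantor set $C$ can be approximated by rationals belonging to $C$. The metric form of the question asks for a series whose convergence decides the size of the set of well approximable points, as in the theorems of Khintchine and Jarn\'ik. Such a series is known when a rational is measured by the unreduced denominator read off from its ternary expansion. This is the work of Fishman and Simmons \cite{FS} and of Tan, Wang, and Wu \cite{TWW}, and Baker \cite{Bak} extended it to overlapping iterated function systems. As Baker explains, the obstacle to using ordinary denominators is that one does not know how much cancellation takes place when the fraction is reduced. In this paper we determine the effect of this cancellation for $C$ and obtain the metric theory for ordinary denominators.

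The rest of this section fixes terminology and states our main result, Theorem \ref{main}. Section \ref{applications} reviews earlier work and draws some consequences. Theorem \ref{main} is proved in Section \ref{proofs}, and Section \ref{MTP} extends it to Hausdorff measures.

\subsection{Background on the Cantor set}

The set $C$ consists of the numbers $\sum_{j\geq1}2a_j3^{-j}$ with $a_j\in\{0,1\}$. Its dimension is
$$\delta=\frac{\log 2}{\log 3}=0.6309\ldots.$$
Prescribing $a_1,\ldots,a_n$ defines a cylinder of level $n$. The natural measure $\mu$ gives each such cylinder mass $2^{-n}$, and it is the restriction of $\mathcal H^\delta$ to $C$. A dimension function is a continuous non-decreasing function $F:(0,\infty)\to(0,\infty)$ tending to $0$ at $0$, and $\mathcal H^F$ is the associated Hausdorff measure.

We write $\den x$ for the denominator of a rational $x$ in lowest terms. For $\psi:\N\to(0,\infty)$ and $T\geq1$ let
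\begin{align*}
W(\psi)&=\{x\in C:|x-r|<\psi(\den r)\text{ for infinitely many }r\in C\cap\mathbb Q\},\\
\cN(T)&=\#\{r\in C\cap\mathbb Q:\den r\leq T\}.
\end{align*}

\subsection{Statement of Theorem \ref{main}}

For $q\in\N$ let
$$L(q)=\min\{l+n:\ l\geq0,\ n\geq1,\ q\text{ divides }3^l(3^n-1)\text{ or }3^l(3^n+1)\}.$$
If $3\nmid q$, let $n(q)$ be the least $n\geq1$ such that $3^n\equiv1$ or $3^n\equiv q-1 \pmod{2q}$. Euler's function is denoted by $\varphi$.

\begin{thm}\label{main}
Let $\psi:\N\to(0,\infty)$ be non-increasing.
\begin{enumerate}
\item If $F$ is a dimension function and
$$\sum_{q=1}^\infty\varphi(q)\Big(\frac23\Big)^{L(q)}F(\psi(q))<\infty,$$
then $\mathcal H^F(W(\psi))=0$. For $F(r)=r^\delta$ the conclusion is $\mu(W(\psi))=0$.
\item If
$$\sum_{q=1}^\infty\varphi(q)\Big(\frac23\Big)^{L(q)}\psi(q)^\delta=\infty,$$
then $\mu(W(\psi))=1$.
\item As $T\to\infty$,
$$\cN(T)\sim2\sum_{q\leq T,\ 3\nmid q}2^{\lfloor\log_3(T/q)\rfloor}\varphi(q)\Big(\frac23\Big)^{n(q)}.$$
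\end{enumerate}
\end{thm}

\begin{remark}
There are $\varphi(q)$ reduced fractions with denominator $q$. Each is described by $L(q)$ ternary digits, after which the expansion repeats or is reflected. If these digits were random, the fraction would lie in $C$ with probability $(2/3)^{L(q)}$. This is essentially the heuristic of Rahm, Solomon, Trauthwein, and Weiss \cite{RSTW}, who also noticed the parity condition and the reflection symmetry that enter the definition of $n(q)$. Statement 3 shows that no further correction affects the main term of $\cN(T)$.
\end{remark}

\begin{remark}
Statement 2 fails without monotonicity. No element of $C$ has reduced denominator $3^n-1$, but the series diverges if $\psi(q)=1/q$ for these $q$, however small $\psi$ is elsewhere.
\end{remark}

\begin{remark}
The proof has three stages. An entropy argument shows that most rationals in $C$ have a denominator $q$ that is shared by nearly $q^\delta$ of them (Proposition \ref{denominators}). An inverse theorem identifies these denominators (Propositions \ref{inverse} and \ref{structure}). A pair correlation estimate then shows that the rationals of $C$ are well spread at the scale of their mean spacing (Proposition \ref{ubiquity}). We use the inequality $\delta>1/2$ and the particular digits of $C$, and we make no claim for other self-similar sets.
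\end{remark}

\noindent\textbf{Notation.} The symbols $\ll$, $\asymp$, $O$ and $o$ have their usual meanings. The letter $p$ denotes a prime and $e(x)=e^{2\pi ix}$. We write $\ord q$ for the multiplicative order of $3$ modulo $q$, and $\omega(q)$ and $\rad q$ for the number and the product of the primes dividing $q$. Shannon entropy and mutual information are denoted by $H$ and $I$, and logarithms are natural. Periodic always means purely periodic.

\section{Applications to intrinsic Diophantine Approximation}\label{applications}

\subsection{Background}

Levesley, Salp, and Velani \cite{LSV} settled the metric theory on $C$ for denominators that are powers of $3$. For approximation by arbitrary rationals, B\'enard, He, and Zhang \cite{BHZ} proved Khintchine's theorem for $\mu$. For approximation by all rationals of $C$, Broderick, Fishman, and Reich \cite{BFR} proved a Dirichlet theorem. Fishman and Simmons \cite{FS} introduced the height $3^l(3^n-1)$, where $l$ and $n$ are the preperiod and the period. Writing $W^*(\psi)$ for the analogue of $W(\psi)$ with this height, the definitive result is the following.

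\begin{thm}[Tan, Wang, and Wu \cite{TWW}]\label{TWW}
If $\psi$ is non-increasing, then $\mu(W^*(\psi))$ is $0$ or $1$ according as $\sum_n n2^n\psi(3^n)^\delta$ converges or diverges.
\end{thm}

Baker \cite{Bak} generalised this to higher dimensions and to systems with overlaps, and deduced sufficient conditions for full measure with reduced denominators.

Necessary conditions require upper bounds for $\cN(T)$. It was conjectured in \cite{BFR} that $\cN(T)\ll T^{\delta+\eps}$ and that $\mu(W(q\mapsto q^{-1-\eps}))=0$. The bounds $T^\delta\log T\ll\cN(T)\ll T^{2\delta}$ appear in \cite{RSTW,Sch}. Chow, Varj\'u, and Yu \cite{CVY} saved a small power in the corresponding upper bound for sets with one missing digit in larger bases. Daviaud \cite{Dav} found the dimension of the analogue of $W(\psi)$ in which the denominators have boundedly many prime factors.

\subsection{Applications}

The sum in Statement 3 of Theorem \ref{main} is estimated in Section \ref{counting}; see \eqref{NG} and \eqref{Gsize}. The outcome is the following.

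\begin{cor}\label{size}
For large $T$,
$$T^\delta\exp\big((\log\log T)^{9/5}\big)\ll\cN(T)\leq T^\delta\exp\big((\log T)^{2\delta-1+o(1)}\big).$$
\end{cor}

We also show there that the series in Statement 1 converges if and only if
\begin{equation}\label{condensed}
\sum_{k=1}^\infty\cN(3^k)F(\psi(3^k))<\infty.
\end{equation}
This gives the next corollary.

\begin{cor}
If $\psi(q)=q^{-1}\exp(-(\log q)^\alpha)$ with $\alpha>2\delta-1=0.2618\ldots$, then $\mu(W(\psi))=0$. If $\psi(q)=q^{-1}\exp(-(\log\log q)^{9/5})$ for large $q$, then $\mu(W(\psi))=1$.
\end{cor}

Thus both conjectures from \cite{BFR} hold, while the series in Theorem \ref{TWW} is not the right one for reduced denominators. Proposition \ref{structure} and \eqref{preperiod} also give a statistical form of the expectation, expressed in \cite{FS}, that rationals in $C$ have logarithmic periods.

\begin{cor}
All but $O(T^\delta)=o(\cN(T))$ of the rationals counted by $\cN(T)$ have ternary period at most $2\log_3T+O(\sqrt{\log T})$.
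\end{cor}

\section{Proof of Theorem \ref{main}}\label{proofs}

\subsection{Technical preliminaries}

Let $K=C/2\subset[0,1/2]$, the set with ternary digits $0$ and $1$. For $3\nmid q$ let
$$A_q=\{y\in K\cap\mathbb Q:\den y=q\}.$$
The elements of $A_q$ have periodic digits, and multiplication by $3$ modulo $1$ permutes them. For a word or sequence $z$ with entries in $\{-1,0,1\}$, let $\val z=\sum_jz_j3^{-j}$, and let the weight $\wt z$ be the number of non-zero entries. We use four elementary facts.

\begin{enumerate}
\item[(F1)] Distinct periodic sequences $z$ have distinct values. Hence, if $q<3^N$, a periodic sequence with value in $q^{-1}\Z$ is determined by any $N$ consecutive entries. Likewise, a periodic sequence whose value has denominator less than $3^m$ is determined by any $2m$ consecutive entries.
\item[(F2)] For each $\eps>0$ there is $\kappa>0$ such that at most $2^{\eps N}$ words of length $N$ have weight at most $\kappa N$.
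\item[(F3)] For $s>0$, at most $T^s\prod_{p\in\mathcal P}(1-p^{-s})^{-1}$ integers up to $T$ have all their prime factors in $\mathcal P$. Their number is therefore $T^{o(1)}$ if $\#\mathcal P\leq(\log T)^{1+o(1)}$. This includes the divisor bound.
\item[(F4)] At most $2m$ primes have $\ord p=m$, and all are congruent to $1$ modulo $m$. Hence $\sum_{p\mid3^n-1}p^{-s}\ll\sum_{m\mid n}m^{1-2s}\leq n^{1-2s+o(1)}$ for fixed $0<s<1/2$.
\end{enumerate}
In particular,
\begin{equation}\label{divsum}
\sum_{d\mid3^{2n}-1}d^{-1/3}\leq\exp(n^{1/3+o(1)}).
\end{equation}
We need two deeper results. The first is the following, and the second is quoted in Section \ref{counting}.

\begin{thm}[\cite{Bou,BGK}]\label{Bourgain}
Fix $\eps>0$. Let $\Gamma$ be a subgroup of $(\Z/q\Z)^*$ with $\#\Gamma\geq q^\eps$, and let $\gcd(\xi,q)=1$. Then $\sum_{g\in\Gamma}e(\xi g/q)=o(\#\Gamma)$ uniformly as $q\to\infty$. If $q$ is a sufficiently large prime, the sum has modulus at most $q^{-c}\#\Gamma$, where $c=c(\eps)>0$.
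\end{thm}

As noted in \cite{RSTW}, it follows that
\begin{equation}\label{order}
\ord q\leq q^{o(1)}\quad\text{whenever }A_q\neq\emptyset.
\end{equation}
Otherwise Weyl's criterion would give a sequence of orbits in $K$ that equidistribute in $\R/\Z$.

\begin{lemma}\label{equi}
Let $w$ be an integer whose $n$ ternary digits are independent and uniform in $\{0,1\}$, and let $3\nmid d$. If $\log d\leq n^{0.95}$, then $\P(w\equiv\rho\bmod d)=(1+o(1))/d$ uniformly as $n\to\infty$. There is an absolute $\eps_0>0$ such that $\P(w\equiv\rho\bmod d)\ll d^{-0.99}$ for $d\leq3^{\eps_0n}$.
\end{lemma}

\begin{proof}
Let $3^{m-1}\leq d<3^m$ and $R=\lfloor n/m\rfloor$. By Fourier inversion, and H\"older's inequality applied to $R$ blocks of $m$ digits,
$$|d\,\P(w\equiv\rho\bmod d)-1|\leq\sum_{\xi\not\equiv0\bmod d}\ \prod_{j=0}^{m-1}|\cos(\pi3^j\xi/d)|^R.$$
Write $\xi/d\equiv\val z$ modulo $1$. The word $z_1\ldots z_m$ is non-zero and determines $\xi$. If $z_{j+1}\neq0$, then $3^j\xi/d$ is at distance at least $1/6$ from $\Z$. So the sum is at most $(1+2(\sqrt3/2)^R)^m-1$, which gives both claims.
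\end{proof}

\subsection{Counting denominators}

The aim of this subsection is the following bound.

\begin{prop}\label{denominators}
For every $\eps>0$ and all $T,V\geq1$,
$$\#\{q\leq T:3\nmid q,\ \#A_q\geq V\}\ll_\eps T^{1/2+\eps}V^{-1/(2\delta)}.$$
\end{prop}

We work in $\R/\Z$, and \emph{invariant} refers to multiplication by $3$. The symbol $o(1)$ refers to $T\to\infty$ with all auxiliary constants fixed. A \emph{$k$-sum} is a random variable $Y=X_1+\cdots+X_k$, where the $X_i$ are independent and have finitely supported invariant laws on $K$. A \emph{factor} is a function of $(X_1,\ldots,X_k)$ whose level sets are permuted by multiplication by $3$.

The first lemma says that a $k$-sum remains far from uniform under any conditioning. Its proof is the classical generalised character argument; see \cite{HMP}.

\begin{lemma}\label{bias}
For $k\in\N$ and $\eta>0$ there are $m_0\in\N$ and $c>0$ with the following property. For every $k$-sum $Y$ and every $\sigma$-algebra $\mathcal F$, with probability at least $1-\eta$,
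$$\max_{1\leq m\leq m_0}|\E[e(mY)\mid\mathcal F]|\geq c.$$
\end{lemma}

\begin{proof}
Let $\lambda_1,\ldots,\lambda_k$ be arbitrary invariant probability measures on $K$. We claim that their convolution $\lambda$ is singular. Along a subsequence of $j$, the functions $e(3^jy)$ converge weakly in each $L^2(\lambda_i)$, to $\chi_i$ say. We have $|\chi_i|=1$ at any atoms located at the fixed points $0$ and $1/2$. On the rest of $K$ the function $\sin2\pi y$ is positive. By invariance, the integral of $\sin(2\pi3^jy)$ over a given subset of $K\setminus\{0,1/2\}$ of positive measure is bounded below uniformly in $j$. Thus $\chi_i\neq0$ almost everywhere.

Let $B$ carry the absolutely continuous part of $\lambda$ and be null for the singular part. By the Riemann--Lebesgue lemma, $1_B(y)e(3^jy)\to0$ weakly in $L^2(\lambda)$. Pulling back to the product space gives
$$1_B(y_1+\cdots+y_k)\prod_i\chi_i(y_i)=0$$
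almost everywhere. So $\lambda(B)=0$, proving the claim.

Consequently there is a trigonometric polynomial $0\leq P\leq1$ with Lebesgue integral less than $1/4$ and $\int P\,d\lambda>1-\eta/2$. The last condition is open in $(\lambda_1,\ldots,\lambda_k)$. By weak-$*$ compactness, the degree of $P$ can be bounded by some $m_0=m_0(k,\eta)$. Markov's inequality gives $\E[P(Y)\mid\mathcal F]\geq1/2$ with probability at least $1-\eta$. Expanding $P$ proves the lemma with $c=1/(8m_0)$.
\end{proof}

For $\Delta\geq0$, call an integer $Q$ \emph{$(k,\Delta)$-full} if there are a $k$-sum $Y$ and a factor $Z$ such that $QY$ is a function of $Z$ and $H(Y\mid Z)\geq\log Q-\Delta$. We count these integers by combining a Fourier expansion with a divisor bound, as is done for a different purpose in \cite{CVY}.

\begin{lemma}\label{full}
For fixed $k$, at most $e^{2\Delta}T^{o(1)}$ integers $Q\leq T$ are $(k,\Delta)$-full.
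\end{lemma}

\begin{proof}
Let $Q$ be full, and let $\xi$ be the logarithm of $Q$ times the conditional probability of the value of $Y$ given $Z$. Then $\E\xi\leq\Delta$. Given $Z$, the variable $Y$ takes at most $Q$ values, so the negative part of $\xi$ has mean at most $1$. Hence $\P(\xi\leq2\Delta+2)\geq1/2$.

Apply Lemma \ref{bias} with $\eta=1/4$, conditioning on the orbit of $Y$. For some $m\leq m_0$ we obtain an invariant event of probability at least $1/(4m_0)$ on which $\xi\leq2\Delta+2$ and the mean of $e(m\,\cdot)$ over the orbit of $Y$ has modulus at least $c$. Put
$$N=\log T,\quad J=\lceil N/\sqrt{\log N}\rceil,\quad M=\lceil Ne^{2\sqrt{\log N}}\rceil,\quad S(y)=\frac1M\sum_{j=0}^{M-1}e(3^jmy).$$
On each such orbit $|S|$ has mean at least $c$, so $|S|\geq c/2$ on a proportion at least $c/2$ of it. Therefore, for some value of $Z$, the inequalities $\xi\leq2\Delta+2$ and $|S(Y)|\geq c/2$ hold with conditional probability $\gg1$. Thus some coset of $Q^{-1}\Z/\Z$ contains $\gg Qe^{-2\Delta}$ points where $|S|\geq c/2$. Averaging $|S|^{2J}$ over this coset gives
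$$\P(Q\text{ divides }ms)\gg e^{-2\Delta}(c/2)^{2J}=e^{-2\Delta}T^{-o(1)},\qquad s=\sum_{i=1}^J(3^{j_i}-3^{j_i'}),$$
where the exponents are independent and uniform in $[0,M)$.

We sum over $Q\leq T$ and $m\leq m_0$. If a given number is a sum of at most $J$ powers of $3$, there are at most $1+\log_3J$ choices for the largest power. Hence $\P(s=0)\leq(2J\log J/M)^J\leq1/T$ for large $T$. If $s\neq0$, then $ms$ has $O(M)$ prime factors, and so it has $T^{o(1)}$ divisors up to $T$ by (F3). The probabilities therefore sum to at most $T^{o(1)}$.
\end{proof}

The next two lemmas describe how entropy grows under addition. The first is a finite version of an argument of Lindenstrauss, Meiri, and Peres \cite{LMP}.

\begin{lemma}\label{growth}
For $0<\eps<1$ there is $k$ such that, if $q\leq T$ and $Y$ is a sum of $k$ independent uniform elements of $A_q\neq\emptyset$, then
$$\log\#A_q\leq\delta H(Y)+\eps\log T+O_\eps(1).$$
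\end{lemma}

\begin{proof}
Let $(a_j)$ be the stationary digit sequence of a uniform element of $A_q$, and let $3^{N-1}\leq T<3^N$. The numbers $u_j=H(a_1\mid a_2,\ldots,a_j)$ are non-increasing, and $\sum_{j\leq N}u_j=\log\#A_q$ by (F1). If $t$ of $u_1,\ldots,u_N$ are at least $\eps/2$, then $\log\#A_q\leq t\log2+\eps N/2$.

Let $U_i$ be the integer formed by the first $t$ digits of the $i$th summand, and let $U=\sum U_i\bmod3^t$. Given $Y$ there are at most $k$ possibilities for $U$, so $H(Y)\geq H(U)-\log k$. For $j\leq t$, condition on all the residues $U_i\bmod3^{j-1}$. The next digit of $U$ is then, up to translation, a sum in $\Z/3\Z$ of $k$ independent digits. Each has mean conditional entropy $u_j\geq\eps/2$, so its non-trivial Fourier coefficients have mean modulus at most $1-c(\eps)$. Those of the sum have mean modulus at most $(1-c(\eps))^k$. For large $k$ the chain rule gives $H(U)\geq(1-\eps/2)t\log3$, and the lemma follows.
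\end{proof}

\begin{lemma}\label{prime}
For $0<\eps<1$ there are $R$ and $p_0$ with the following property. Let $3\nmid q$, let $U\in\Z/q\Z$ have an invariant law, and let $U'$ be a sum of $R$ independent copies of $U$. Suppose that $dp\mid q$, $p\geq p_0$ and $\ord p\geq p^\eps$. If $H(U\bmod dp\mid U\bmod d)\geq\eps\log p$, then
$$H(U'\bmod dp\mid U'\bmod d)\geq(1-\eps)\log p.$$
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that the value of $U\bmod dp$ has conditional probability at most $p^{-\eps/2}$ given $U\bmod d$. This event is invariant. The conditional entropy of $U$ in the hypothesis is at most $(\eps/2+\P(\mathcal E))\log p+1$, so $\P(\mathcal E)\geq\eps/3$ for large $p$.

Given $\mathcal E$ and $U\bmod d$, the law of $U\bmod dp$ is a measure $\lambda$ on a coset of $d\Z/dp\Z\cong\Z/p\Z$. Let $D\in\Z/p\Z$ be the difference of two independent samples from $\lambda$. After averaging over $U\bmod d$ given $\mathcal E$, the law of $D$ is invariant and $\P(D=0)\leq p^{-\eps/2}/\P(\mathcal E)$. By Theorem \ref{Bourgain} there is $\gamma=\gamma(\eps)>0$ such that
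$$\E|\widehat\lambda(\xi)|^2=\E\,e(\xi D/p)\leq p^{-\gamma}\qquad(\xi\neq0).$$
Choose $R$ so that, with probability at least $1-\eps/2$, at least $1/\gamma$ of the copies satisfy $\mathcal E$. Fix such a set of copies and condition also on all the copies modulo $d$. By Parseval's identity and independence, the conditional law of $U'\bmod dp$ has mean squared $\ell^2$ norm at most $2/p$. Its mean entropy is therefore at least $\log(p/2)$. As conditioning reduces entropy, the entropy in the conclusion is at least $(1-\eps/2)\log(p/2)$.
\end{proof}

We now divide the primes of $q$ into two classes. Fix $0<\theta<1$. A \emph{chain} is a sequence of integers $\ell=h_0>h_1>\cdots>h_J=1$ in which every ratio $h_j/h_{j+1}$ is prime. By induction, at most $\ell^2$ chains start at $\ell$. Suppose that $p\mid3^\ell-1$ and $p\nmid\ell$. The \emph{level} of $p$ is the largest $j$ with $\ord p\mid h_j$. We call $p$ \emph{light} if $p<h_j^\theta$ for this $j$, and \emph{heavy} otherwise. No prime of level $J$ is light. The \emph{part} of $q$ belonging to a set of primes is the largest divisor of $q$ composed of those primes.

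\begin{lemma}\label{chain}
Every $q\leq T$ with $3\nmid q$ has a chain starting at $\ord q$ such that, for each $j$, the light part of $q$ of level $j$ is at most $T^\theta$. For every chain, the number of squarefree integers up to $X$ composed of heavy primes is $O_{\theta,\eps}(X^{1/2+\eps})$.
\end{lemma}

\begin{proof}
Suppose that $h=h_j>1$ has been chosen. For each prime power $r^a$ exactly dividing $h$, let $q_r$ be the part of $q$ belonging to the primes $p<h^\theta$ with $r^a\mid\ord p\mid h$. Since $\ord p<p<h^\theta$ for these primes,
$$\sum_r\log(r^a)\log q_r\leq\theta\log h\,\log T.$$
So some $q_r$ is at most $T^\theta$, and we take $h_{j+1}=h/r$.

Every heavy prime up to $X$ has order dividing $h$, where $h$ is the largest term of the chain not exceeding $X^{1/\theta}$. By (F4), each $m\mid h$ is the order of at most $\min\{2m,X/m\}\leq\sqrt{2X}$ primes up to $X$. By the divisor bound, the sum of $p^{-1/2-\eps}$ over heavy primes is $O_{\theta,\eps}(1)$. Now apply (F3).
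\end{proof}

Fix such a chain for each $q$. By \eqref{order}, only $T^{o(1)}$ chains occur among the $q\leq T$ with $A_q\neq\emptyset$.

Light primes may be plentiful, and we control them by differencing. The principle that a biased function is nearly determined by its differences is used for polynomials in \cite{BoV}.

\begin{lemma}\label{light}
For $0<\eps<1$ one can choose $\theta$ so that, for large $T$, at most $T^\eps$ integers $q\leq T$ with $A_q\neq\emptyset$ have a given chain and a given non-light part.
\end{lemma}

\begin{proof}
For each such $q$, choose $0=j_0<\cdots<j_B=J$ with $B\leq2/\theta$ so that the light part of $q$ with levels in each $[j_{i-1},j_i)$ is at most $T^{2\theta}$. There are at most $2^J\leq\ell=T^{o(1)}$ choices. It is therefore enough to bound a family $\mathcal Q$ of such $q$ with the same choice. Take $q_1,\ldots,q_k$ independent and uniform in $\mathcal Q$, take $X_i$ uniform in $A_{q_i}$, and let $Y=\sum X_i$.

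\smallskip
\noindent\textbf{A lower bound for $H(Y)$.} Let $q_i'$ be the part of $q_i$ belonging to the primes that divide no other $q_j$. Then $q_i'$ divides both $q_i$ and $\den Y$. By (F3), each of
$$H(q_i'\mid q_i),\qquad H(q_i'\mid Y),\qquad H\big(q_i\mid q_i',(q_j)_{j\neq i}\big)$$
is $o(\log T)$. Hence $I(Y;q_i)\geq\log\#\mathcal Q-o(\log T)$. Since the $q_i$ are independent,
\begin{equation}\label{lowerH}
H(Y)\geq\sum_iI(Y;q_i)\geq k\log\#\mathcal Q-o(\log T).
\end{equation}

\smallskip
\noindent\textbf{An upper bound for $H(Y)$.} Decompose $Y\in\mathbb Q/\Z$ into its $p$-primary components. Let $Z_i$ be the sum of the components at non-light primes and at light primes of level less than $j_i$. These are successively finer factors, with $H(Z_0)\leq\log T$ and $Z_B=Y$.

Fix $i\geq1$, and put $h=h_{j_i}$ and $D=(3^h-1)Y$. If $p$ is light and $p^a\mid3^\ell-1$, then $\ord p^a=\ord p$, because $p\nmid\ell$. So $3^h-1$ annihilates the light components of level at least $j_i$ and is invertible on the other light components. In particular $D$ is a function of $Z_i$. Given $Z_{i-1}$, different values of $Z_i$ give values of $D$ that differ by a non-zero rational of denominator at most $T^{4k\theta}$. Thus $Z_i$ is determined by $Z_{i-1}$ and the first $n=\lceil4k\theta\log_3T\rceil$ ternary digits of $D$. It follows that
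\begin{equation}\label{trivialstep}
H(Z_i\mid Z_{i-1})\leq4k\theta\log T+O(1).
\end{equation}

We improve this for most $i$. Let $\eta>0$, and take $m_0$ and $c$ from Lemma \ref{bias}. Choose an integer $w$ with $\log(4m_0)\leq\eta w\log3$, and put $\gamma=\eta c^29^{-w}/4$. The martingales $M_i(m)=\E[e(mY)\mid Z_i]$ are bounded by $1$. So all but $m_0/\gamma$ indices $i$ satisfy
$$\sum_{m\leq m_0}\|M_i(m)-M_{i-1}(m)\|_2^2\leq\gamma.$$
Fix such an $i$. By invariance, the same bound holds for $M_i'(m)=\E[e(3^hmY)\mid Z_i]$ and the corresponding $M_{i-1}'(m)$. Since $M_i'(m)=M_i(m)e(mD)$, we obtain
$$\sum_{m\leq m_0}\|M_{i-1}(m)e(mD)-M_{i-1}'(m)\|_2^2\leq4\gamma.$$
Choose $m\leq m_0$, as a function of $Z_{i-1}$, to maximise $|M_{i-1}(m)|$. Lemma \ref{bias} and Chebyshev's inequality show that, outside an event of probability $2\eta$,
$$|e(mD)-M_{i-1}'(m)/M_{i-1}(m)|\leq3^{-w}.$$
Given $Z_{i-1}$, this leaves at most $2m_0$ possibilities for the first $w$ digits of $D$. Their entropy given $Z_{i-1}$ is thus at most $\log(4m_0)+2\eta w\log3\leq3\eta w\log3$. By invariance this holds for every block of $w$ digits. Covering the first $n$ digits by blocks gives
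\begin{equation}\label{goodstep}
H(Z_i\mid Z_{i-1})\leq12\eta k\theta\log T+O(1).
\end{equation}

Summing \eqref{trivialstep} and \eqref{goodstep} and comparing with \eqref{lowerH}, we find
$$\frac{\log\#\mathcal Q}{\log T}\leq\frac1k+24\eta+\frac{4\theta m_0}{\gamma}+o(1).$$
The constants $m_0$ and $\gamma$ depend only on $k$ and $\eta$. Choosing $k$ and $\eta$ first, and then $\theta$, makes the right side less than $\eps/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{denominators}]
It suffices to prove the bound with $O(\eps)$ in place of $\eps$, for small $\eps$. Take $k,R,p_0,\theta$ from Lemmas \ref{growth}, \ref{prime} and \ref{light}, and fix the chain. Write $q=q_Lq_0q_H$, where $q_L$ is the light part and $q_H$ is the part belonging to the heavy primes with $p\geq p_0$ and $\ord p\geq p^\eps$. Only $O(X^{2\eps})$ primes up to $X$ have $\ord p<p^\eps$, and every other prime of $q_0$ divides $\ell$ or is less than $p_0$. By (F3) there are at most $T^{3\eps+o(1)}$ possibilities for $q_0$.

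Let $Y$ be the $k$-sum of Lemma \ref{growth} and let $U=qY\in\Z/q\Z$. Write $q_H=p_1\cdots p_M$ as a product of primes, and put $d_i=q_Lp_1\cdots p_i$. Call a prime $p$ \emph{deficient} if, for some $i$ with $p_i=p$,
$$H(U\bmod d_i\mid U\bmod d_{i-1})<\eps\log p.$$
Write $q_H=q_1q_2$, where $q_1$ is the deficient part. The chain rule gives $H(Y)\leq\log q-(1-\eps)\log\rad q_1$. By Lemma \ref{growth},
$$\rad q_1\ll T^{1+3\eps}V^{-1/\delta}.$$
By Lemma \ref{chain} and (F3), there are $\ll T^{1/2+O(\eps)}V^{-1/(2\delta)}$ possibilities for $q_1$.

Now fix $q_0$ and $q_1$. For each possible $q_2$ select one corresponding $q$. Let $Y'$ be a sum of $R$ independent copies of its $Y$, and let $Y_L'$ and $Y_2'$ be the components of $Y'$ belonging to $q_L$ and $q_2$. Apply Lemma \ref{prime} at every $i$ with $p_i\mid q_2$. Dropping the conditioning on the deficient primes and using the chain rule, we get
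$$H(Y_2'\mid Y_L')\geq(1-\eps)\log q_2.$$

Let $r=\lceil1/\eps\rceil$. Take any $r$ possible values $q_2^{(1)},\ldots,q_2^{(r)}$, with least common multiple $Q_2$, and put $Q=q_0q_1Q_2\leq T^r$. Let $Y^*$ be the sum of independent copies of the corresponding variables $Y'$, and let $Z$ be the list of their light components. Then $QY^*$ is a function of $Z$. The addition map from the product of the groups of orders $q_2^{(i)}$ to $Q_2^{-1}\Z/\Z$ has a kernel of size $\prod_iq_2^{(i)}/Q_2$. Hence
$$H(Y^*\mid Z)\geq\log Q_2-\eps r\log T\geq\log Q-(1+\eps r)\log T.$$
So $Q$ is $(kRr,(1+\eps r)\log T)$-full. By Lemma \ref{full} there are at most $T^{2+2\eps r+o(1)}$ such $Q$, and each comes from $T^{o(1)}$ tuples. Taking $r$th roots leaves at most $T^{4\eps+o(1)}$ possibilities for $q_2$. Finally, Lemma \ref{light} leaves at most $T^\eps$ possibilities for $q_L$.
\end{proof}

\subsection{An inverse theorem}

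By (F1), $\#A_q\leq2^N$ when $q<3^N$. We now describe the cases of near equality. We first show that $K$ has a small intersection with a slightly dilated copy of itself.

\begin{lemma}\label{dilation}
There are absolute constants $s\in\N$ and $\eta_0>0$ with the following property. If $N$ is large, $3^{-N/2}\leq|\alpha|\leq3^{-s}$ and $t\in\R$, then the set $\{y\in K:(1+\alpha)y+t\in K\}$ has at most $2^{(1-\eta_0)N}$ different initial words of length $N$.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the initial words of $y$ and $(1+\alpha)y+t$, and let $z=a'-a$ entrywise. The number $\val(z_1\ldots z_j)$ is within $3^{-j}/2$ of $\alpha y+t$. So $a_1\ldots a_i$ leaves at most two possibilities for $z_1\ldots z_{i+s}$. Each non-zero $z_j$ determines $a_j$. Proceeding in blocks of length $s$, we obtain
$$\sum_{(a,z)}2^{\wt z}\leq2^{N+\lceil N/s\rceil},$$
where the sum is over the pairs that occur.

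By (F2), choose $\kappa$ so that at most $2^{N/4}$ words have weight at most $\kappa N$, and let $s=\lceil2/\kappa\rceil$. There are $O(2^{(1-\kappa/2)N})$ pairs with $\wt z>\kappa N$. Each of the remaining $z$ confines $y$ to an interval of length $3^{-N}/|\alpha|\leq3^{-N/2}$, and so occurs with $O(2^{N/2})$ words $a$.
\end{proof}

\begin{prop}\label{inverse}
For every $\eps>0$ there is $\eta>0$ such that the following holds for large $N$. If $q<3^N$ and $\#A_q\geq2^{(1-\eta)N}$, then
$$q\mid r(3^n-\sigma)$$
for some $1\leq r\leq3^{\eps N}$, some $n$ with $|n-N|\leq\eps N$, and some $\sigma\in\{1,-1\}$.
\end{prop}

\begin{proof}
We may assume that $\eps$ is small. Let $m=\lfloor\eps N\rfloor$. By the Cauchy--Schwarz inequality, at least $2^{N+m-2\eta N}$ pairs in $A_q\times A_q$ agree in their first $N-m$ digits. Let $z$ be the entrywise difference of the digits of such a pair. Let $z'$ be its block in positions $(N-m,N]$, and $z''$ its block in positions $(N,2N-m]$.

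By (F1), $z'$ determines $z$. Also, an element of $A_q$ is determined by its digits in positions $(N-m,2N-m]$. So a given $z$ comes from at most $2^{N-\wt z'-\wt z''}$ pairs. Since $\sum_{z'}2^{-\wt z'}\leq2^m$, at least half of the pairs have $\wt z''\leq2\eta N+1$. These pairs give at least $2^{m-2\eta N-1}$ different sequences $z$.

If $\eta$ is small, (F2) shows that two of these sequences have the same block $z''$. Their values differ by some $r/q>0$. They agree in positions $[1,N-m]$ and $(N,2N-m]$, so
$$3^Nr\equiv r'\pmod q,\qquad 0<r<3^m,\quad|r'|<3^m.$$
Here $r'\neq0$, because $r<q$.

We claim that $r'/r=\pm3^j$ for some $j\in\Z$. By Dirichlet's theorem there are an even $k\geq2$, bounded by an absolute constant, and $i\in\Z$ such that $\alpha=(r'/r)^k3^{-i}-1$ satisfies $|\alpha|\leq3^{-s}$. Put
$$u=r'^k3^{\max\{-i,0\}},\qquad v=r^k3^{\max\{i,0\}}.$$
Then $u/v=1+\alpha$, $|i|\leq km+1$, $v\leq2\cdot3^{2km}$, and $3^{kN-i}v\equiv u\pmod q$. For $y\in A_q$, the fractional part of $3^{kN-i}y$ lies in $K$. It equals $(1+\alpha)y+b/v$ for an integer $b$ with $|b|\leq v$. If $\alpha\neq0$, then $|\alpha|\geq1/v\geq3^{-N/2}$, and Lemma \ref{dilation} gives
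$$\#A_q\leq(2v+1)2^{(1-\eta_0)N}.$$
This is false for small $\eps$ and $\eta$. So $\alpha=0$, which proves the claim. We have $|j|\leq m$, and the proposition holds with $n=N-j$.
\end{proof}

We now return to $C$. Let $x=\sum2a_j3^{-j}$. We say that $x$ has \emph{symmetry} $(n,1)$ if $a_{j+n}=a_j$ for all $j$, and symmetry $(n,-1)$ if $a_{j+n}=1-a_j$ for all $j$. The $2^n$ points with symmetry $(n,\sigma)$ are
\begin{equation}\label{symmetric}
x=\frac{2w+\iota}{3^n-\sigma},\qquad w=\sum_{j=1}^na_j3^{n-j},\quad\iota=\frac{1-\sigma}2.
\end{equation}
If $\sigma=1$, put $E=(3^n-1)/2$ and $\nu=w$. If $\sigma=-1$, let $E$ be the odd part of $3^n+1$ and put $\nu=2w+1$.

A \emph{type} is a triple $\tau=(n,\sigma,d)$ with $d\mid E$. The point \eqref{symmetric} \emph{has type} $\tau$ if $\gcd(\nu,E)=d$. Its denominator is then $q_\tau$, where $q_\tau=E/d$ for $\sigma=1$ and $q_\tau=(3^n+1)/d$ for $\sigma=-1$. The proportion of residues $w$ modulo $E$ with $\gcd(\nu,E)=d$ is
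$$\pi_\tau=\frac{\varphi(E/d)}E=\frac{2\varphi(q_\tau)}{3^n-\sigma}.$$
We call $\tau$ \emph{regular} if $d\leq e^{\sqrt n}$. A periodic point of $C$ is \emph{irregular} if it has no regular type.

\begin{prop}\label{structure}
The sum of $(\den x)^{-\delta}$ over all irregular periodic points $x\in C$ is finite.
\end{prop}

\begin{proof}
We may sum $q^{-\delta}$ instead, where $y=x/2$ and $q=\den y$. Fix a small $\eps>0$, take $\eta<1$ from Proposition \ref{inverse}, and let $3^{N-1}\leq q<3^N$. Since $\delta>1/2$, Proposition \ref{denominators} and a dyadic decomposition in $V$ show that the sets $A_q$ with $\#A_q<2^{(1-\eta)N}$ contain at most $3^{N(\delta-\eta(\delta-1/2)+o(1))}$ points in total. Their contribution is summable over $N$.

For each remaining large $q$, take $n$ and $\sigma$ from Proposition \ref{inverse}. Write $(3^n-\sigma)/q=d/b$ in lowest terms. Then $b\leq3^{\eps N}$, so both $6b$ and $d$ are at most $3^{3\eps n}$. Moreover
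$$q^{-\delta}\asymp2^{-n}d^\delta b^{-\delta}.$$
For $y\in A_q$ with digits $a_j$, define the periodic sequence $z_j=a_{j+n}-\sigma a_j-\iota\in\{-1,0,1\}$. With $w$ as in \eqref{symmetric},
$$(3^n-\sigma)y=w+\val z+\iota/2.$$
Thus $z$ and $w$ determine $y$, and $b=\den(\val z+\iota/2)$ depends only on $z$. Multiplying by $b$ shows that, given $z$ and $d$, the integer $w$ lies in one class modulo $d$. In addition, $z$ determines $\wt_n z$ digits of $w$, where $\wt_nz=\wt(z_1\ldots z_n)$. By Lemma \ref{equi}, the number of possible $w$ is
$$\ll2^n\min\{2^{-\wt_nz},d^{-0.99}\}\leq2^n2^{-\wt_nz/100}d^{-0.98}.$$
Since $\delta-0.98<-0.34$, the contribution of a given $(n,\sigma,z,d)$ is
\begin{equation}\label{contribution}
\ll b^{-\delta}2^{-\wt_nz/100}d^{-0.34}.
\end{equation}

If $z=0$, then $x$ has symmetry $(n,\sigma)$, and the last entry of the corresponding type is at most $2d$. Irregularity forces $2d>e^{\sqrt n}$. By \eqref{divsum}, the sum of \eqref{contribution} over these $d$ is $\ll e^{-c\sqrt n}$ for some $c>0$.

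Now consider the $z\neq0$ with $3^{m-1}\leq2b<3^m$, so that $m\leq3\eps n$. Choose $R=\lfloor n/(2m)\rfloor$ disjoint blocks of $2m$ positions in $[1,n]$. By (F1), $z$ is non-zero on each block and is determined by any one of them. If the least weight of a block is $j$, then $\wt_nz\geq jR$. Put $t=2^{1-R/100}$, which is at most $1/10$ for small $\eps$. Then
$$\sum_zb^{-\delta}2^{-\wt_nz/100}\ll2^{-m}n\big((1+t)^{2m}-1\big)\ll n2^{-m/2-n/(200m)}\leq n2^{-\sqrt n/10}.$$
Summing over $m$, and over $d$ by \eqref{divsum}, again gives $O(e^{-c\sqrt n})$. This is summable over $n$.
\end{proof}

\subsection{Proof of Statements 1 and 3 from Theorem \ref{main}}\label{counting}

\begin{lemma}\label{sieve}
Let $\tau=(n,\sigma,d)$ be regular. Suppose that a block of at least $n/4$ consecutive digits of $w$ is uniformly random and that the other digits are fixed. Then $\P(\gcd(\nu,E)=d)=(1+o(1))\pi_\tau$, uniformly as $n\to\infty$.
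\end{lemma}

\begin{proof}
Let $P$ be the product of the primes up to $n^{3/4}$ that divide $E/d$. By (F4), the reciprocals of the larger primes dividing $E$ sum to $o(1)$. By Lemma \ref{equi}, the conditions $d\mid\nu$ and $\gcd(\nu/d,P)=1$ hold with probability $(1+o(1))\varphi(P)/(dP)=(1+o(1))\pi_\tau$.

We must remove the cases where also $dp\mid\nu$ for a prime $p>n^{3/4}$ dividing $E/d$. If $p\leq\exp(n^{3/4})$, this has probability $O(\pi_\tau/p)$ by Lemma \ref{equi}. For each of the $O(n)$ larger primes, conditioning on all but $\lfloor n^{3/4}/\log3\rfloor$ consecutive digits gives $\P(p\text{ divides }\nu)\ll\exp(-\delta n^{3/4})$. Since $\pi_\tau\gg e^{-\sqrt n}/n$, the total removed is $o(\pi_\tau)$.
\end{proof}

Let $x\in C$ be periodic with denominator $q$. Of the two digits that can be placed in front of $x$, one continues the period, and the other multiplies the denominator by $3$. After the second choice, every further digit also multiplies it by $3$. Hence the rationals of $C$ whose denominator is one of $q,3q,\ldots,3^lq$ are obtained, once each, by placing an arbitrary word of length $l$ in front of a periodic point with denominator $q$. Therefore
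\begin{equation}\label{preperiod}
\cN(T)=\sum_{\substack{x\in C\text{ periodic}\\ \den x\leq T}}2^{\lfloor\log_3(T/\den x)\rfloor}.
\end{equation}
For a type with $q_\tau\leq T$ put $l_\tau=\lfloor\log_3(T/q_\tau)\rfloor$. Define
$$v_\tau=d^\delta\pi_\tau=d^{\delta-1}\frac{\varphi(E/d)}{E/d},\qquad G(T)=\sum_{q_\tau\leq T}v_\tau.$$
Since $3^{l_\tau+n}\asymp Td$, we have $2^{l_\tau+n}\pi_\tau\asymp T^\delta v_\tau$. By \eqref{divsum}, the types that are not regular contribute $O(1)$ to $G(T)$. The regular ones have $n\ll\log T$.

For given $(n,\sigma)$ put $\lambda=\sum_{p\mid E}p^{\delta-1}$. Comparison with an Euler product gives an absolute $A\geq1$ such that
\begin{equation}\label{Euler}
\frac{\varphi(E)}Ee^{\lambda/2}\leq\sum_{d\mid E}v_\tau\leq\sum_{d\mid E}v_\tau e^{\omega(d)}\leq e^{A\lambda}.
\end{equation}
We claim that, for large $T$,
\begin{equation}\label{Gsize}
(\log\log T)^{9/5}\leq\log G(T)\leq(\log T)^{2\delta-1+o(1)}.
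\end{equation}
The upper bound follows from \eqref{Euler} and (F4). For the lower bound we use a theorem of R.~C.~Baker and Harman \cite{BH}: for large $X$, at least $X/(\log X)^{O(1)}$ primes $p\leq X$ have $p-1$ free of prime factors exceeding $X^{0.2961}$. Put $y=(\log\log T)/5$, and let $n$ be the product, over the primes up to $y$, of their largest powers not exceeding $y^3$. Then $n\leq e^{4y}\leq\log_3T$, and at least $y^{3-o(1)}$ primes up to $y^3$ divide $(3^n-1)/2$. So $\lambda\geq y^{3\delta-o(1)}$ for $(n,1)$. As $3\delta>9/5$, the claim follows from \eqref{Euler}.

\begin{proof}[Proof of Statement 3]
An integer $q$ equals $q_\tau$ for a type with first entry $n$ exactly when $3^n\equiv1$ or $q-1$ modulo $2q$. Suppose that $\tau$ is regular with $n$ large, and that $q_{\tau'}=q_\tau$ with $n'\leq n$. Then $n-n'=O(\sqrt n)$ and $q_\tau\mid3^{2(n-n')}-1$. This forces $n'=n$, and then $\tau'=\tau$. So a large $q$ belongs to at most one regular type, and that type has $n=n(q)$.

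By Proposition \ref{structure}, the irregular points contribute $O(T^\delta)$ to \eqref{preperiod}. Since $G(T)\to\infty$, Lemma \ref{sieve} gives
\begin{equation}\label{NG}
\cN(T)\sim\sum_{\tau\text{ regular},\ q_\tau\leq T}2^{l_\tau+n}\pi_\tau\asymp T^\delta G(T).
\end{equation}
Here $2^n\pi_\tau\sim2\varphi(q_\tau)(2/3)^n$. The terms in Statement 3 that do not come from regular types total $O(T^\delta)$. This proves the formula.
\end{proof}

The function $G$ depends on the unknown factorisations of the numbers $3^n\pm1$. The following lemma supplies the regularity we need, whatever those factorisations are.

\begin{lemma}\label{slow}
Fix $(n,\sigma)$, and let $m(Y)$ be the sum of $v_\tau$ over $d\geq Y$. For $\kappa>0$ and $t\geq1$,
$$m(Y/t)\ll_\kappa t^\kappa(m(Y)+1).$$
If $\lambda$ exceeds an absolute constant, then the $d$ with $\omega(d)+1\leq\lambda/4$ contribute at most half of $m(Y)$.
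\end{lemma}

\begin{proof}
Write $v(d)=v_\tau$. If $p\mid E$ and $p\nmid d$, then $v(dp)\geq p^{\delta-1}v(d)$. For $P\geq1$, the sum of $p^{\delta-1}$ over such primes with $p\geq P$ is at least $\lambda-P-2\omega(d)^\delta$. Each product $dp$ arises in at most $\omega(d)+1$ ways. Hence
$$\sum_{d\geq Y/P}v(d)\,\frac{\max\{0,\lambda-P-2\omega(d)^\delta\}}{\omega(d)+1}\leq m(Y).$$
Taking $P=1$ gives the second claim.

By \eqref{Euler}, the $d$ with $\omega(d)>A\lambda$ have total weight at most $1$. For the other $d$ the fraction above is at least $1/(4A)$, provided $\lambda$ is large in terms of $P$. If $\lambda$ is not large, the total weight is $O_P(1)$. Thus $m(Y/P)\leq4Am(Y)+O_P(1)$. Iterating with $P^\kappa\geq4A$ gives the first claim.
\end{proof}

\begin{proof}[Proof of Statement 1]
Sum Lemma \ref{slow} over the pairs $(n,\sigma)$ with $n\ll\log T$. As $\log T\ll G(T)$, this gives $G(4T)\ll G(T)$. Therefore
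\begin{equation}\label{doubling}
\cN(4T)\ll\cN(T).
\end{equation}
Let $\mathcal M(T)=\sum_{q\leq T}\varphi(q)(2/3)^{L(q)}$. Summing first over the power of $3$ in $q$ gives
$$\mathcal M(T)\asymp\sum_{q\leq T,\ 3\nmid q}(T/q)^\delta\varphi(q)(2/3)^{L(q)}.$$
For $3\nmid q$ we have $L(q)\leq n(q)$. Also, one of $q/2,q,2q,4q$ is an integer $q'$ with $n(q')\leq L(q)$. So $\cN(T)\ll\mathcal M(T)\ll\cN(4T)$, and hence $\mathcal M(T)\asymp\cN(T)$.

Since $F\circ\psi$ is non-increasing, partial summation shows that the series in Statement 1 converges if and only if $\sum_{r\in C\cap\mathbb Q}F(\psi(\den r))$ does. By \eqref{doubling} this is also equivalent to \eqref{condensed}. Covering $W(\psi)$ by the intervals that define it proves Statement 1.
\end{proof}

\subsection{Proof of Statement 2 from Theorem \ref{main}}

We prove that the rationals of $C$ form a locally ubiquitous system in the sense of Beresnevich, Dickinson, and Velani \cite{BDV}, at the finest possible scale. Put $\Lambda_k=\lfloor\log_2\cN(3^k)\rfloor$.

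\begin{prop}\label{ubiquity}
There is an absolute $c>0$ with the following property. For every cylinder $B$ and all sufficiently large $k$, a proportion at least $c$ of the cylinders of level $\Lambda_k$ in $B$ contain a rational with denominator at most $3^k$.
\end{prop}

\begin{proof}
Write $T=3^k$, $\Lambda=\Lambda_k$ and $G=G(T)$. Implied constants are independent of $B$ once $k$ is large.

\smallskip
\noindent\textbf{Choice of types.} In the notation of Lemma \ref{slow}, $v(td)\leq t^{\delta-1}(t/\varphi(t))v(d)$. That lemma therefore gives, for each $\kappa>0$,
\begin{equation}\label{multiples}
\sum_{\tau\text{ regular},\ q_\tau\leq T,\ t\mid d}v_\tau\ll_\kappa t^{\delta-1+\kappa}G.
\end{equation}
In particular this sum is $\ll t^{-1/3}G$.

Call $t$ \emph{exceptional} if it divides a non-zero sum of at most $\kappa_0\log t$ terms $\pm3^i$ with $0\leq i\leq2\log t$. We fix $\kappa_0>0$ so small that, by counting these sums and using the divisor bound, there are $O(X^{1/4})$ exceptional numbers up to $X$.

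Let $\mathcal G$ consist of the regular types with $q_\tau\leq T$ such that
$$\lambda\geq\frac{\log G}{2A},\qquad\omega(d)+1>\frac\lambda4,\qquad d\text{ has no exceptional divisor }t\geq\sqrt d.$$
By \eqref{Euler} and \eqref{Gsize}, the first condition removes weight $O(k\sqrt G)=o(G)$. By Lemma \ref{slow}, the second removes at most $G/2$. As $d\geq\omega(d)!$, these two conditions imply that $d\to\infty$ and $\lambda+\log G=o(\log d)$, uniformly as $k\to\infty$. By \eqref{multiples}, the third condition then removes $o(G)$. Hence $\sum_{\tau\in\mathcal G}v_\tau\asymp G$.

For $\tau\in\mathcal G$ write $l=l_\tau$ and $f=l+n-\Lambda$. By \eqref{NG},
$$f=\log_3d-\log_2G+O(1)=(1+o(1))\log_3d.$$
So $f\to\infty$ and $\lambda\ll f\ll\sqrt n$. For any $X\geq f$, Mertens' theorem gives
\begin{equation}\label{Mertens}
\sum_{p\mid E,\ p>\sqrt X}\frac1p\leq\sum_{\sqrt X<p\leq X^2}\frac1p+\lambda X^{-2\delta}\ll1.
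\end{equation}
In particular $\pi_\tau\gg1/(d\log f)$.

\smallskip
\noindent\textbf{The first moment.} Let $a\in\{0,1\}^\Lambda$ be uniform among the words whose cylinders lie in $B$. For $s\in\{0,1\}^f$, let $w$ be the integer formed by the last $n$ digits of the word $as$, that is, by its positions $(l,l+n]$. Let $X_\tau$ be the number of $s$ for which $\gcd(\nu,E)=d$. If $X_\tau>0$, the cylinder of $a$ contains a rational with denominator at most $3^lq_\tau\leq T$. By Lemma \ref{sieve},
$$\E X_\tau\sim\rho_\tau:=2^f\pi_\tau\asymp v_\tau/G.$$
So $X=\sum_{\tau\in\mathcal G}X_\tau$ has mean $\asymp1$. By the Cauchy--Schwarz inequality it suffices to prove that $\E X^2\ll1$.

\smallskip
\noindent\textbf{Pairs of types.} Let $\tau,\tau'\in\mathcal G$ with $f\geq f'$, and put $t=\gcd(d,d')$. Primed symbols refer to $\tau'$. Choose $s$ and $s'$ independently and uniformly, and identify words with the integers that they represent in base $3$. The \emph{diagonal} is the event that $\tau=\tau'$ and $s=s'$. Let $P_{\tau,\tau'}$ be the probability that both gcd conditions hold off the diagonal, so that
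$$\E X_\tau X_{\tau'}=1_{\tau=\tau'}\E X_\tau+2^{f+f'}P_{\tau,\tau'}.$$
We claim that, for an absolute $\eta_1>0$,
\begin{equation}\label{pairs}
\frac{P_{\tau,\tau'}}{\pi_\tau\pi_{\tau'}}\ll
\begin{cases}
1&\text{if }t\leq\exp(f^{0.9}),\\
t^{0.02}&\text{if }\exp(f^{0.9})<t\leq3^{\eps_0f/2},\\
1+t^{1-\delta}2^{-\eta_1f}&\text{if }t>3^{\eps_0f/2}.
\end{cases}
\end{equation}

Suppose first that one of $n,n'$ is at least twice the other. Then at least a quarter of the longer of $w,w'$ is a block of random digits not used by the shorter. Lemma \ref{sieve} shows that the ratio is $O(1)$.

Otherwise $w$ and $w'$ share a block $u$ of $\gg n$ random digits ending at position $\Lambda$. It contributes $3^fu$ to $w$ and $3^{f'}u$ to $w'$. By Lemma \ref{equi}, $u$ is equidistributed modulo every number of size $\exp(O(\sqrt n))$ that is coprime to $3$.

\smallskip
\noindent\emph{The first two ranges.} Let $P$ and $P'$ be the products of the primes up to $\sqrt f$ dividing $E/d$ and $E'/d'$. By \eqref{Mertens}, the gcd conditions confine $w$ to $O(\pi_\tau dP)$ classes modulo $dP$, and $w'$ to $O(\pi_{\tau'}d'P')$ classes modulo $d'P'$. Put $t_1=\gcd(dP,d'P')\leq te^{O(\sqrt f)}$.

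Fix one class of each kind, and fix all digits outside $u$ and $s$. The two congruences are compatible only if $s$ lies in a certain class modulo $t_1$, and they then determine $u$ modulo $dPd'P'/t_1$. So the ratio in \eqref{pairs} is
$$\ll t_1\max_\rho\P(s\equiv\rho\bmod t_1).$$
Lemma \ref{equi} now gives the first two bounds.

\smallskip
\noindent\emph{The third range.} We keep only the conditions $d\mid\nu$ and $d'\mid\nu'$. They determine $u$ modulo $dd'/t$, and they imply that $t$ divides
$$U=(2w+\iota)-3^{f-f'}(2w'+\iota'),$$
which does not involve $u$. Since $\pi_\tau\pi_{\tau'}\gg1/(dd'\log^2f)$, it suffices to show that
\begin{equation}\label{goal}
\P(t\text{ divides }U,\text{ off the diagonal})\ll t^{-\delta}2^{-2\eta_1f}.
\end{equation}
Let $\kappa_1=\min\{\kappa_0,\eps_0,1\}/20$. By (F2), choose $0<\kappa_2\leq\kappa_1$ so that at most $2^{\kappa_1f/2}$ words of length $f$ have weight at most $\kappa_2f$. Put $j=\min\{\lfloor\log_3t\rfloor-1,f'\}$. As $t\leq d'$, we have $2^{-j}\leq t^{-\delta}2^{o(f)}$.

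Let $z$ be the entrywise difference of the first $j$ digits of $s$ and $s'$. Each value of $z$ has probability $2^{-j-\wt z}$. When all other digits are fixed, at most one value of $z$ gives $t\mid U$. So the case $\wt z>\kappa_2f$ contributes at most $2^{-j-\kappa_2f}$ to \eqref{goal}.

Now let $\wt z\leq\kappa_2f$. Suppose that $f-j\geq\kappa_1f$ or $|l-l'|\geq2\kappa_1f$. Then there is a block of $\lfloor\kappa_1f\rfloor$ random digits, not involved in $z$, that belongs to just one of $w$ and $w'$. Given all other digits, at most one value of this block gives $t\mid U$. The contribution to \eqref{goal} is $\ll2^{-j}2^{\kappa_1f/2}2^{-\kappa_1f}$.

In the remaining case we show that $t\mid U$ occurs only on the diagonal. Here $t>3^{(1-\kappa_1)f}$, $i:=f-f'<\kappa_1f$, and $|n-n'|<3\kappa_1f$. As $t$ divides $3^{2|n-n'|}-1$, we get $n=n'$, and then $\sigma=\sigma'$. So $l-l'=i$. Let $b$ be the block of $a$ in positions $(l',l]$. Then $w-3^iw'=s-3^is'-3^nb$, and hence $t$ divides
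$$U+2(3^n-\sigma)b=2(s-3^is'-\sigma b)+\iota(1-3^i).$$
The right side is a sum of at most $2(\kappa_2+3\kappa_1)f+2\leq\kappa_0\log t$ signed powers of $3$, with exponents at most $f\leq2\log t$. Since $t\geq\sqrt d$ divides $d$, it is not exceptional, and so this sum is zero. Thus
$$2w+\iota\equiv3^i(2w'+\iota)\pmod{3^n-\sigma}.$$
When both gcd conditions hold, this gives $d=d'$. Then $\tau=\tau'$, $i=0$, and the vanishing of the sum gives $s=s'$.

The last step used the gcd conditions, so we make the reduction to \eqref{goal} precise in this case. The event $\wt z\leq\kappa_2f$ contributes nothing to $P_{\tau,\tau'}$. It is independent of $u$, so it can be discarded before the gcd conditions are relaxed, and \eqref{goal} is needed only on its complement. This proves \eqref{pairs}.

\smallskip
\noindent\textbf{The second moment.} Fix $\tau$, multiply \eqref{pairs} by $\rho_{\tau'}$, and sum over $\tau'$ with $f'\leq f$. By \eqref{multiples} the result is
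$$\ll_\kappa1+\sum_{t\mid d,\ t>\exp(f^{0.9})}t^{-0.3}+2^{-\eta_1f}\sum_{t\mid d}t^\kappa.$$
The first sum is at most
$$\exp(-0.1f^{0.9})\sum_{t\mid d}t^{-0.2}\leq\exp(-0.1f^{0.9}+O(f^{0.8}))=o(1).$$
The last term is $o(1)$ by the divisor bound, if $\kappa$ is small in terms of $\eta_1$. Therefore $\E X^2\ll\sum_\tau\rho_\tau\ll1$.
\end{proof}

\begin{proof}[Proof of Statement 2]
By \eqref{condensed}, $\sum_k\cN(3^k)\psi(3^k)^\delta=\infty$. Let $j_k\geq0$ be the least integer with $3^{-\Lambda_k-j_k}<\psi(3^k)$. Then $2^{-j_k}\asymp\min\{1,\cN(3^k)\psi(3^k)^\delta\}$, so $\sum_k2^{-j_k}=\infty$.

Fix a cylinder $B$. In each cylinder supplied by Proposition \ref{ubiquity}, choose one rational with denominator at most $3^k$. Let $B_k$ be the union of the cylinders of level $\Lambda_k+j_k$ that contain the chosen rationals. For large $k$,
$$c\mu(B)2^{-j_k}\leq\mu(B_k)\leq\mu(B)2^{-j_k}.$$
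By \eqref{preperiod} we have $\cN(3T)\geq2\cN(T)$, so $\Lambda_{k+1}\geq\Lambda_k+1$. For $k<k'$, the cylinders of level $\Lambda_{k'}$ meeting $B_k$ therefore have total measure at most $\mu(B)(2^{-j_k}+2^{k-k'})$. It follows that
$$\mu(B_k\cap B_{k'})\leq\mu(B)(2^{-j_k}+2^{k-k'})2^{-j_{k'}}.$$
As $\sum_k\mu(B_k)=\infty$, the lemma of Kochen and Stone \cite{KS} gives
$$\mu(\limsup B_k)\geq\limsup_{M\to\infty}\frac{(\sum_{k\leq M}\mu(B_k))^2}{\sum_{k,k'\leq M}\mu(B_k\cap B_{k'})}\geq c^2\mu(B).$$
If $x\in B_k$, then some chosen rational $r$ satisfies $|x-r|<\psi(3^k)\leq\psi(\den r)$ and $|x-r|\leq3^{-\Lambda_k}$. So every irrational point of $\limsup B_k$ lies in $W(\psi)$. We have shown that $\mu(W(\psi)\cap B)\geq c^2\mu(B)$ for every cylinder $B$. The martingale convergence theorem now gives $\mu(W(\psi))=1$.
\end{proof}

\section{Applications of the mass transference principle}\label{MTP}

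Since $C$ is Ahlfors regular, Theorem 3 of Beresnevich and Velani \cite{BV} applies to it in the following form.

\begin{thm}\label{transference}
Let $F$ be a dimension function with $r^{-\delta}F(r)$ monotonic. Let $x_i\in C$ and $r_i\to0$. If $\limsup B(x_i,F(r_i)^{1/\delta})$ has full $\mu$-measure, then
$$\mathcal H^F(C\cap\limsup B(x_i,r_i))=\mathcal H^F(C).$$
\end{thm}

This yields the analogue of Jarn\'ik's theorem for Mahler's problem.

\begin{thm}\label{Jarnik}
Let $\psi:\N\to(0,\infty)$ be non-increasing, and let $F$ be a dimension function with $r^{-\delta}F(r)$ monotonic. Then
$$\mathcal H^F(W(\psi))=
\begin{cases}
0&\text{if }\sum_q\varphi(q)(2/3)^{L(q)}F(\psi(q))<\infty,\\
\mathcal H^F(C)&\text{if }\sum_q\varphi(q)(2/3)^{L(q)}F(\psi(q))=\infty.
\end{cases}$$
\end{thm}

\begin{proof}
The convergence case is Statement 1 of Theorem \ref{main}. In the divergence case we may assume that $\psi\to0$, as otherwise $W(\psi)=C$. Apply Statement 2 to the non-increasing function $(F\circ\psi)^{1/\delta}$, and then apply Theorem \ref{transference}.
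\end{proof}

Taking $F(r)=r^s$ and using \eqref{condensed} with Corollary \ref{size}, we obtain
$$\dim_HW(\psi)=\frac{\delta}{\max\{1,\vartheta\}},\qquad\vartheta=\liminf_{q\to\infty}\frac{-\log\psi(q)}{\log q},$$
for every non-increasing $\psi$. This is the formula stated as a conjecture in \cite{Dav}.

\end{document}
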